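\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\I{\mathcal{I}}
\def\L{\mathcal{L}}
\def\G{\mathcal{G}}
\def\e{\mathbf{e}}
\def\one{\mathbf{1}}
\def\Fav{\operatorname{Fav}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Buffon's needle and the critical case for overlapping iterated function systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Buffon's needle problem asks how fast the average length of the projections of the $\delta$-neighbourhood of a one-dimensional self-similar set tends to zero. Mattila showed that the decay cannot be faster than $1/\log(1/\delta)$. This rate is known to be attained by constructions that use fresh randomness at every scale.

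We prove that self-similar sets attain it too. For every sufficiently large $m$, it is the exact order of decay for almost every planar self-similar set generated by $m$ homotheties of ratio $1/m$. The proof counts overlapping pairs and triples of cylinders by averaging over the translation vectors.
\end{abstract}

\section{Introduction}

\subsection{Overlaps when length is conserved}
Many sets are built by replacing an interval with finitely many smaller intervals and repeating the operation inside each of them. If the total length decreases at each step, then the measure of the union decays exponentially. If it increases, then one expects a positive amount of measure to survive. At the threshold the total length is constant, and measure can be lost only through overlaps. This leads to the following question.
\begin{center}
When total length is conserved, how quickly do overlaps destroy the measure of the union?
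\end{center}
We answer it for typical self-similar constructions with many maps. As a consequence we solve Buffon's needle problem for the corresponding planar sets. We first recall the background to both topics.

\subsection{Fractal Geometry}
An iterated function system, or IFS, is a finite family of contractions $\{S_a\}_{a\in\I}$ of $\R^d$. Its attractor is the unique non-empty compact set $X$ with $X=\bigcup_aS_a(X)$. Suppose that $S_a(x)=A_ax+t_a$, where the $A_a$ are fixed invertible matrices of norm less than $1/2$, and put $\lambda=\sum_a|\det A_a|$. Falconer \cite{Fal} and Solomyak \cite{Sol} computed the dimension of $X$ for almost every choice of the translations. If $\lambda>1$ then $X$ almost surely has positive Lebesgue measure \cite{JPS}. Under stronger hypotheses, Feng and Feng \cite{FF} showed that it has interior points. For $\lambda>1$, Baker and Koivusalo \cite{BK} studied the images of a small target under all compositions of length $n$. They showed that these images typically cover a set of measure comparable to the sum of their measures, for infinitely many $n$, when the target has volume $\lambda^{-n}$.

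We are concerned with the critical value $\lambda=1$. Given $m\geq3$ and $t\in\R^m$, let $X_t\subset\R$ be the attractor of
\[
S_a(x)=\frac{x}{m}+t_a,\qquad a\in\I=\{1,\ldots,m\}.
\]
For almost every $t$ this set has dimension one and Lebesgue measure zero; see \cite{Fal,PSS}, and \cite{Hoc} for much finer information about the dimension. We write $E(\delta)$ for the closed $\delta$-neighbourhood of a set $E$, and $\L$ for Lebesgue measure. Our question asks for the size of $\L(X_t(\delta))$.

\subsection{Favard length}
Let $\pi_\theta(z)=\ip{z}{(\cos\theta,\sin\theta)}$. The Favard length of a compact set $E\subset\R^2$ is
\[
\Fav(E)=\frac1\pi\int_0^\pi\L(\pi_\theta E)\,d\theta.
\]
Up to normalisation, it is the probability that a random line meets $E$. Given $z=(z_1,\ldots,z_m)\in(\R^2)^m$, let $K_z$ be the attractor of the maps $x\mapsto x/m+z_a$. For a non-empty open set of $z$ the $m$ pieces of $K_z$ are disjoint. In that case $K_z$ is an Ahlfors regular, purely unrectifiable set of dimension one, and Besicovitch's projection theorem gives $\Fav(K_z(\delta))\to0$. Buffon's needle problem, put forward by Peres and Solomyak \cite{PS}, is to find the rate.

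Write $\delta=m^{-n}$. Mattila \cite{Mat} proved a lower bound of order $1/n$. Nazarov, Peres and Volberg \cite{NPV} proved the upper bound $n^{-1/6+\epsilon}$ for the four-corner Cantor set, and Marshall \cite{Mar} improved the exponent to $1/5$. Other power laws are known for small $m$ and for certain rational product sets \cite{LZ,BLV,LM}. For general $z$ and $m$, Bond and Volberg \cite{BoV} obtained the bound $e^{-c\sqrt{\log n}}$. Mattila's bound is not always sharp, since Bateman and Volberg \cite{BaV} proved a lower bound of order $(\log n)/n$ for the four-corner set.

The rate $1/n$ is attained by random sets. This was shown in expectation in \cite{PS,Zha,VV}, and almost surely by Chang, Shmerkin and Suomala \cite{CSS}. All of these models make new independent choices at each stage. To our knowledge it has been open whether any self-similar set attains the rate $1/n$, or even $n^{-1+\epsilon}$ for small $\epsilon$.

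\section{Statements of results}
Our main result is the following.

\begin{thm}\label{favard}
There exists $m_0$ with the following property. Let $m\geq m_0$. Then for Lebesgue almost every $z\in(\R^2)^m$ there exists $C>0$ such that
\[
\frac{C^{-1}}{\log(1/\delta)}\leq\Fav(K_z(\delta))\leq\frac{C}{\log(1/\delta)}\qquad\text{for all }0<\delta<1/2.
\]
\end{thm}

In particular, there are self-similar sets with disjoint pieces whose Favard length decays at the fastest possible rate. We deduce Theorem \ref{favard} from a statement on the line. Throughout, $Q=[-1,1]^m$.

\begin{thm}\label{line}
Let $m\geq m_0$. Then the following hold.
\begin{enumerate}
\item The function $\Phi^+(t)=\sup_{0<\delta<1/2}\log(1/\delta)\L(X_t(\delta))$ is integrable on $Q$.
\item The function $\Phi^-(t)=\inf_{0<\delta<1/2}\log(1/\delta)\L(X_t(\delta))$ is positive almost everywhere on $Q$.
\end{enumerate}
\end{thm}

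\begin{remark}
The new content lies in the upper bounds. The constant $m_0$ given by our proof is very large. We do not treat small $m$, and we do not exhibit a specific $z$. In particular, we do not determine the rate for the four-corner Cantor set.
\end{remark}

\begin{remark}
Our starting point is the method of \cite[Lemmas 3.5 and 5.1]{BK}. There one fixes the scale at which the images of a target have total volume one, and sorts pairs of words by their first disagreement. One then counts the overlapping pairs by freezing all translations but one and integrating over the last. When $\lambda>1$ the resulting series converges, so overlaps are rare. When $\lambda=1$ each of the $n$ levels contributes a constant, and this only gives the lower bound $1/n$.

We use the count in the opposite direction, to show that a cylinder typically does overlap about $n$ others. For this we must also count triples, and both counts must hold for individual parameters at all scales simultaneously. We achieve this by carrying out the freezing argument in $L^2$, where the frozen translations supply square root cancellation.
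\end{remark}

\begin{remark}
Several other ideas are borrowed. Passing from stacks of cylinders to small projections by a maximal inequality is due to \cite{NPV}, as is the plan of detecting overlaps through a lower bound for a Riesz product. The Fourier form of transversality goes back to Peres and Schlag \cite{PSch}; see also \cite{FF}. Lemma \ref{mahler} adapts the limit argument of Boyd and Lawton \cite{Law}, and the comparison of a Mahler measure with that of a face of the Newton polytope \cite{Smy}.
\end{remark}

Section \ref{prelim} fixes notation and proves the cancellation estimate. Section \ref{basic} reduces the problem to bounds for two moments. Theorem \ref{line} is proved in Section \ref{mainproof}, and Theorem \ref{favard} in Section \ref{last}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We always assume that $m$ exceeds a sufficiently large absolute constant. We write $f\ll g$ if $|f|\leq Cg$, where $C$ depends at most on $m$. A constant is called \emph{absolute} if it does not depend on $m$ either. We put $e(x)=e^{2\pi ix}$ and $[x]=1+|x|$.

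Let $\e_1,\ldots,\e_m$ be the standard basis of $\R^m$. For a finite or infinite word $u$ over $\I$ we let
\[
\Gamma(u)=\sum_{i\geq1}m^{1-i}\e_{u_i},\qquad x_u=\ip{\Gamma(u)}{t}.
\]
We write $u|n$ for the prefix of length $n$ and $\sigma$ for the shift, so that $\Gamma(u)=\Gamma(u|n)+m^{-n}\Gamma(\sigma^nu)$. For $w\in\I^n$, the composition $S_w=S_{w_1}\circ\cdots\circ S_{w_n}$ is the map $x\mapsto x_w+m^{-n}x$. If $t\in Q$ then $|x_u|\leq3/2$ for every $u$. For infinite words $u,v$ we have
\begin{equation}\label{leading}
\|\Gamma(u)-\Gamma(v)-(\e_{u_1}-\e_{v_1})\|_\infty\leq\frac1{m-1}\leq\frac1{10}.
\end{equation}

A \emph{random word} has independent letters that are uniform in $\I$. The symbols $\P$ and $\E$ always refer to random words, with $t$ fixed. Let $\mu_t$ be the law of $x_u$ for an infinite random word $u$. Then
\begin{equation}\label{product}
|\widehat{\mu_t}(\xi)|=\prod_{i\geq0}|P(\xi m^{-i}t)|,\qquad\text{where }P(y)=\frac1m\sum_{a\in\I}e(y_a).
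\end{equation}

Fix an even Schwartz function $\varphi\geq0$, independent of $m$, with the following properties: $\varphi\geq1$ on $[-18,18]$, and $\widehat\varphi$ is supported in $[-1,1]$ and non-increasing on $[0,\infty)$. For example, let $\widehat\varphi$ be a large multiple of $g*g$, where $g$ is an even unimodal bump supported in $[-1/100,1/100]$. Put
\[
\varphi_s(x)=m^s\varphi(m^sx),\qquad\psi_0=\varphi_0,\qquad\psi_s=\varphi_s-\varphi_{s-1}\quad(s\geq1).
\]
Then $\|\psi_s\|_1\ll1$, $\|\psi_s\|_\infty\ll m^s$, $\|\psi_s'\|_\infty\ll m^{2s}$, and
\begin{equation}\label{multiplier}
0\leq\widehat{\psi_s}(\xi)\ll[\xi]\,m^{-s}\,\one_{\{|\xi|\leq m^s\}}.
\end{equation}

\subsection{Technical results}
We use the following form of Tur\'an's lemma, due to Nazarov \cite{Naz}.

\begin{thm}\label{turan}
There is an absolute constant $C$ with the following property. Let $f(\eta)=\sum_{a=1}^mc_ae(\eta y_a)$ with $c_a\in\mathbb C$ and $y_a\in\R$. Let $J$ be an interval and let $E\subset J$ have positive measure. Then
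\[
\sup_J|f|\leq\left(\frac{C\L(J)}{\L(E)}\right)^{m-1}\sup_E|f|.
\]
\end{thm}

The next lemma is standard.

\begin{lemma}\label{steinhaus}
There is an absolute constant $C$ such that for all $k\geq5$,
\[
\int_{\T^k}\log\Big|\sum_{a=1}^ke(y_a)\Big|\,dy\geq\frac12\log k-C.
\]
\end{lemma}
\begin{proof}
The sum is a random point in the plane with characteristic function $J_0(|\xi|)^k$, where $J_0$ is the Bessel function. Since $|J_0(x)|\leq(1+cx^2)^{-1/4}$ for an absolute $c>0$, its density is at most $C'/k$ with $C'$ absolute. Hence its modulus is less than $\epsilon\sqrt k$ with probability at most $\pi C'\epsilon^2$, which implies the claim.
\end{proof}

We now describe how we freeze translations. Let $y^1,\ldots,y^g$, with $g\leq4$, be independent random words of fixed finite or infinite lengths, and let $L\geq0$ be an integer.
\begin{itemize}
\item Reveal the first $L+1$ letters of each word.
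\item As a function of these letters, choose $H\subset\I$ with $\#H\leq2$.
\item Reveal the positions and values of all remaining letters that belong to $H$.
\end{itemize}
Let $\G$ be the $\sigma$-algebra generated by this information. Given $\G$, the unrevealed letters are independent and uniform in $\I\setminus H$. For $V\in\R^m$, let $V_H$ consist of the coordinates in $H$ and $V'$ of the others. Let $Q'=[-1,1]^{\I\setminus H}$. Note that each $\Gamma(y^h)_H$ is $\G$-measurable.

\begin{lemma}\label{freeze}
Let $\tau_1,\ldots,\tau_g$ be $\G$-measurable real numbers, and put
\[
V=\sum_h\tau_h\Gamma(y^h),\qquad\Psi(t')=\E\big[e(\ip{V'}{t'})\mid\G\big].
\]
Let $\nu_h\geq0$ be deterministic integers such that $\nu_h$ is at most the length of $y^h$, and $|\tau_h|\geq m^{\nu_h}$ whenever $\nu_h>0$. Then for $\rho\in\{1,2\}$,
\[
\E\int_{Q'}|\Psi(t')|^\rho\,dt'\ll m^{-(\frac\rho2-\frac1{20})\sum_h(\nu_h-L)}.
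\]
\end{lemma}
\begin{proof}
Let $T_h$ be the set of unrevealed positions $i\leq\nu_h$ in $y^h$. By independence, $|\Psi|\leq\prod_h\Psi_h$, where
\[
\Psi_h(t')=\prod_{i\in T_h}\Big|\frac1{m-\#H}\sum_{a\notin H}e(\tau_hm^{1-i}t_a)\Big|.
\]
Let $\omega(t')=\prod_{a\notin H}\varphi(t_a)$. Expanding the eighth power shows that $\int\Psi_h^8\,\omega\,dt'$ is the mean of
\begin{equation}\label{eighth}
\widehat\omega\Big(\tau_h\sum_{i\in T_h}m^{1-i}f_i\Big).
\end{equation}
Here the $f_i$ are independent, and each is a sum of four random vectors $\e_a$, $a\notin H$, minus a sum of four more. The coordinates of $f_i$ are integers in $[-4,4]$. If $i$ is the first position with $f_i\neq0$, then some coordinate of the argument in \eqref{eighth} has modulus at least
\[
|\tau_h|m^{1-i}\Big(1-\frac4{m-1}\Big)>1,
\]
so \eqref{eighth} vanishes. Each $f_i$ is zero with probability at most $24/(m-2)^4$. As $\omega\geq1$ on $Q'$, we obtain
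\[
\|\Psi_h\|_{L^8(Q')}\ll(2m^{-1/2})^{\#T_h}.
\]
Since $g\rho\leq8$, H\"older's inequality gives
\[
\int_{Q'}|\Psi|^\rho\,dt'\ll\prod_h(2m^{-1/2})^{\rho\#T_h}.
\]
Given the first $L+1$ letters of each word, the positions $L+1<i\leq\nu_h$ are revealed independently, each with probability at most $2/m$. When we take expectations, each such position therefore contributes a factor of at most
\[
\frac2m+(2m^{-1/2})^\rho\leq m^{-\frac\rho2+\frac1{20}}.\qedhere
\]
\end{proof}

\section{Basic results}\label{basic}
We first note that some parameters must be excluded. If $t_a=a/m$ then $X_t$ is an interval. If $t_1=t_2$ then $\L(X_t(\delta))$ decays like a power of $\delta$. Thus both statements of Theorem \ref{line} have exceptions. We now give a criterion, valid for each individual $t\in Q$, that rules out such behaviour.

Let $J=[-2,2]$. Then $S_a(J)\subset J$ for all $a$. Put $U_n=\bigcup_{w\in\I^n}S_w(J)$ and $p_n=\L(U_n)$. We have
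\begin{equation}\label{nbhd}
X_t(m^{-n}/2)\subset U_n\subset X_t(4m^{-n}).
\end{equation}
For $w\in\I^n$ let
\[
N_n(w)=\#\{v\in\I^n:|x_v-x_w|\leq5m^{-n}\}.
\]
Thus $N_n\geq1$, and for every infinite word $u$,
\begin{equation}\label{compare}
m^n\mu_t(B(x_u,m^{-n}))\leq N_n(u|n)\leq m^n\mu_t(B(x_u,9m^{-n})).
\end{equation}
Taking $w$ to be random, we define
\[
A(t)=\min\Big\{1,\inf_{n\geq1}\frac{\E N_n}{n}\Big\},\qquad B(t)=\sup_{n\geq1}\frac{\E N_n^2}{n^2}.
\]

\begin{lemma}\label{stack}
Suppose that $\P(N_k\geq M)\geq q$, where $k\geq1$ and $M>0$. Then for all $h\geq1$ and $n\geq0$,
\[
p_{hk+n}\leq\frac CM+(1-q)^hp_n,
\]
where $C$ is absolute.
\end{lemma}
\begin{proof}
We have $U_{hk+n}=\bigcup_{w\in\I^{hk}}S_w(U_n)$. Split each $w$ into $h$ blocks of length $k$, and call a block heavy if $N_k\geq M$ on it. The words with no heavy block form a proportion at most $(1-q)^h$. They contribute measure at most $(1-q)^hp_n$.

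Any other word has a prefix $w'w''$ with $w''$ heavy. Let $l$ be the length of this prefix, and let $x\in S_w(U_n)\subset S_{w'w''}(J)$. There are at least $M$ words $v\in\I^k$ with $|x_{w'v}-x_{w'w''}|\leq5m^{-l}$. Therefore $\mu_t(B(x,9m^{-l}))\geq Mm^{-l}$. So the Hardy--Littlewood maximal function of $\mu_t$ is at least $M/18$ at $x$. By the weak type inequality, the set of such $x$ has measure at most $C/M$.
\end{proof}

\begin{prop}\label{criterion}
Let $t\in Q$ satisfy $A=A(t)>0$ and $B=B(t)<\infty$. Then for all $n\geq1$,
\[
\frac4{\sqrt B}\leq np_n\ll\frac B{A^3}.
\]
\end{prop}
\begin{proof}
The function $Z=\sum_{w\in\I^n}\one_{S_w(J)}$ satisfies $\int Z=4$ and $\int Z^2\leq4\E N_n\leq4n\sqrt B$. The lower bound follows from the Cauchy--Schwarz inequality.

For the upper bound, let $q=A^2/(4B)$ and $h=\lceil2/q\rceil$. By the Paley--Zygmund inequality, $\P(N_k\geq Ak/2)\geq q$ for every $k$. If $n<2h$ then $np_n\leq8h$. If $n\geq2h$, let $k=\lfloor n/(2h)\rfloor\geq n/(4h)$ and $n'=n-hk\in[n/2,n)$. As $(1-q)^h\leq1/4$, Lemma \ref{stack} gives
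\[
np_n\leq\frac{8Ch}A+\frac12n'p_{n'}.
\]
By induction, $np_n\ll h/A\ll B/A^3$.
\end{proof}

\section{Proof of Theorem \ref{line}}\label{mainproof}
By Proposition \ref{criterion}, our task is to show that $B/A^3$ is integrable. We bound $B$ from above by counting triples, and $A$ from below by counting pairs.

\subsection{Counting triples}
Let $u,v,w$ be independent infinite random words and let $j\geq0$. Put
\[
\alpha=\Gamma(u)-\Gamma(v),\qquad\beta=\Gamma(\sigma^jv)-\Gamma(w).
\]
For $j\geq1$, let $\Omega_j$ be the event that $u_1\neq v_1$ and $v_{j+1}\neq w_1$. Let $\Omega_0$ be the event that $u_1,v_1,w_1$ are distinct. We will apply Lemma \ref{freeze} to the four independent words $u$, $v|j$, $\sigma^jv$ and $w$, using the identity
\begin{equation}\label{four}
\xi\alpha+\eta\beta=\xi\Gamma(u)-\xi\Gamma(v|j)+(\eta-\xi m^{-j})\Gamma(\sigma^jv)-\eta\Gamma(w).
\end{equation}
Let
\[
\Delta=\Delta(\alpha,\beta)=\max_{a,b\in\I}|\alpha_a\beta_b-\alpha_b\beta_a|.
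\]
We first show that $\alpha$ and $\beta$ are rarely close to parallel.

\begin{lemma}\label{angle}
For all $j\geq0$ and $k\geq1$ we have $\P(\Omega_j\cap\{\Delta\leq m^{-k}\})\ll m^{-5k/4}$.
\end{lemma}
\begin{proof}
On $\Omega_0$, the coordinates $u_1$ and $w_1$ give $\Delta\geq1/2$ by \eqref{leading}. So assume that $j\geq1$. Take $L=0$ and $H=\{b\}$, where $b=u_1$. On $\Omega_j$, the numbers $\alpha_b$, $\|\alpha\|_\infty$ and $\|\beta\|_\infty$ all lie in $[0.9,1.1]$. If also $\Delta\leq m^{-k}$, then $\kappa=\beta_b/\alpha_b$ satisfies
\[
\|\beta-\kappa\alpha\|_\infty\leq2m^{-k},\qquad\text{and hence}\qquad1/2\leq|\kappa|\leq2.
\]
Redefine $\kappa$ to be $1$ if $\Omega_j$ fails or $|\beta_b/\alpha_b|\notin[1/2,2]$. Then $\kappa$ is $\G$-measurable, and our event implies that $V=m^k(\beta-\kappa\alpha)$ has $\|V'\|_\infty\leq2$. With $\omega$ as in the proof of Lemma \ref{freeze}, Fourier inversion gives
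\[
\P(\|V'\|_\infty\leq2\mid\G)\leq\E[\omega(V')\mid\G]\ll\int_{Q'}|\Psi(t')|\,dt'.
\]
By \eqref{four}, the coefficients of $\Gamma(u)$, $\Gamma(\sigma^jv)$ and $\Gamma(w)$ in $V$ have modulus at least $m^{k-1}$. Lemma \ref{freeze} with $\rho=1$ therefore bounds the probability by a constant times $m^{-27k/20}$.
\end{proof}

For integers $s,s'\geq0$ we define
\[
D_{j,s,s'}(t)=\E\big[\one_{\Omega_j}\,\psi_s(\ip\alpha t)\,\psi_{s'}(\ip\beta t)\big],\qquad S=\max\{s,s'\}.
\]

\begin{lemma}\label{piece}
Uniformly in $j$, we have $\|D_{j,s,s'}\|_{L^1(Q)}\ll m^{-S/80}$.
\end{lemma}
\begin{proof}
Let $L=\lfloor S/20\rfloor$, and reveal the first $L+1$ letters of the four words. These determine $\Omega_j$. They also determine the vectors $\tilde\alpha,\tilde\beta$ obtained by truncating $u,v,\sigma^jv,w$ to length $L+1$. Corresponding $2\times2$ minors of $(\alpha,\beta)$ and $(\tilde\alpha,\tilde\beta)$ differ by at most $m^{-L}$. Let $G$ be the event $\Delta(\tilde\alpha,\tilde\beta)\geq2m^{-L}$. Write $D_{j,s,s'}=D^G+D^{G^c}$ by splitting the expectation according to this event.

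\medskip
\noindent\textbf{Case 1. The complement of $G$.}
Here $\Delta\leq3m^{-L}$. Freezing all translations except the two that realise $\Delta$, we see that
\[
\int_Q|\psi_s(\ip\alpha t)\psi_{s'}(\ip\beta t)|\,dt\ll\Delta^{-1}.
\]
Summing Lemma \ref{angle} over the scales of $\Delta$ gives
\[
\|D^{G^c}\|_{L^1(Q)}\ll\E\big[\Delta^{-1}\one_{\Omega_j\cap\{\Delta\leq3m^{-L}\}}\big]\ll m^{-L/4}\ll m^{-S/80}.
\]

\medskip
\noindent\textbf{Case 2. The event $G$.}
On $G$, let $H$ be a pair of coordinates realising $\Delta(\tilde\alpha,\tilde\beta)$, so that $|\det(\alpha_H,\beta_H)|\geq m^{-L}$. Off $G$, let $H$ be empty. Let $\Psi_{\xi,\eta}$ be the function in Lemma \ref{freeze} for $V=\xi\alpha+\eta\beta$. The conditional expectation of $\psi_s(\ip\alpha t)\psi_{s'}(\ip\beta t)$ given $\G$ equals
\[
\iint\widehat{\psi_s}(\xi)\widehat{\psi_{s'}}(\eta)\,\Psi_{\xi,\eta}(t')\,e(\ip{\xi\alpha_H+\eta\beta_H}{t_H})\,d\xi\,d\eta.
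\]
We apply Jensen's inequality, and then Plancherel's theorem in $t_H\in\R^2$. This yields
\begin{equation}\label{plancherel}
\|D^G\|_{L^2(Q)}^2\leq m^L\iint\widehat{\psi_s}(\xi)^2\,\widehat{\psi_{s'}}(\eta)^2\;\E\int_{Q'}|\Psi_{\xi,\eta}|^2\,dt'\,d\xi\,d\eta.
\end{equation}
Let
\[
\Pi=[\xi]\cdot\min\{m^j,[\xi]\}\cdot[\eta-\xi m^{-j}]\cdot[\eta].
\]
On the support of the integrand we have $\Pi\ll m^{4S}$. Apply Lemma \ref{freeze} to \eqref{four}, with each $\nu_h$ as large as permitted. We obtain
\[
\E\int_{Q'}|\Psi_{\xi,\eta}|^2\,dt'\ll m^{4L}\Pi^{-19/20}\ll m^{4L+S/5}\Pi^{-1}.
\]
By \eqref{multiplier},
\[
\frac{\widehat{\psi_s}(\xi)^2}{[\xi]\min\{m^j,[\xi]\}}\ll m^{-s-\min\{j,s\}},\qquad\frac{\widehat{\psi_{s'}}(\eta)^2}{[\eta]}\ll m^{-s'}.
\]
Substituting into \eqref{plancherel} and using $5L+S/5\leq9S/20$, we find that
\[
\|D^G\|_{L^2(Q)}^2\ll m^{9S/20}\,m^{-s-s'-\min\{j,s\}}\int_{|\xi|\leq m^s}\int_{|\eta|\leq m^{s'}}\frac{d\eta\,d\xi}{[\eta-\xi m^{-j}]}.
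\]
Integrating first in $\eta$ shows that the double integral is $\ll(S+1)m^s$. Integrating first in $\xi$ shows that it is $\ll(S+1)m^{s'+\min\{j,s\}}$. We use the former if $S=s'$ and the latter if $S=s$. In both cases
\[
\|D^G\|_{L^2(Q)}^2\ll(S+1)m^{-11S/20}\ll m^{-S/2}.
\]
Hence $\|D^G\|_{L^1(Q)}\ll m^{-S/4}$, and the lemma follows.
\end{proof}

\begin{prop}\label{upper}
We have $B\in L^p(Q)$ for $p=201/200$.
\end{prop}
\begin{proof}
Define
\[
D^*(t)=\sum_{s,s'\geq0}\sup_{j\geq0}|D_{j,s,s'}(t)|.
\]
We first show that $D^*\in L^p(Q)$. Since $|D_{j,s,s'}|\ll m^{2S}$, Lemma \ref{piece} gives
\begin{equation}\label{interp}
\|D_{j,s,s'}\|_{L^p(Q)}^p\ll m^{S/100-S/80}=m^{-S/400}.
\end{equation}
Let $j\geq4S+1$. In the definition of $\alpha$, but not of $\beta$, replace the tail $\sigma^jv$ by an independent random word. This changes $\ip\alpha t$ by at most $3m^{-j}$. It therefore changes $D_{j,s,s'}(t)$ by $\ll m^{2s+s'-j}\leq m^{-S}$. After the replacement the expectation factorises and does not depend on $j$. Consequently
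\[
\sup_{j\geq0}|D_{j,s,s'}(t)|\ll m^{-S}+\sum_{j=0}^{4S+1}|D_{j,s,s'}(t)|.
\]
Together with \eqref{interp}, this proves that $D^*\in L^p(Q)$.

It remains to show that $B\ll1+D^*$. Let $Y=m^n\mu_t(B(x_u,9m^{-n}))$. By \eqref{compare}, $\E N_n^2$ is at most
\[
\Theta:=\E Y^2=m^{2n}\,\P\big(|x_u-x_v|\leq9m^{-n},\ |x_u-x_w|\leq9m^{-n}\big).
\]
The triples in which two of the words agree in their first $n$ letters contribute at most $3\E Y\leq3\sqrt\Theta$. Hence $\Theta\leq9+2\Theta'$, where $\Theta'$ is the contribution of the remaining triples.

In any triple counted by $\Theta'$, the three points are within $18m^{-n}$ of each other. At the cost of a factor $3$, we may assume that $(v,w)$ is a pair with the longest common prefix. Let $i$ be the length of the common prefix of all three words, and $i+j<n$ that of $v$ and $w$. Put $\ell=n-i$ and $k=\ell-j$. Delete the first $i$ letters from each word, and a further $j$ letters from $w$. The prescribed agreements have probability $m^{-2i-j}$, and $2n-2i-j=\ell+k$. So these triples contribute at most
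\begin{align*}
m^{\ell+k}\,\P\big(\Omega_j,\ |\ip\alpha t|\leq18m^{-\ell},\ |\ip\beta t|\leq18m^{-k}\big)
&\leq\E\big[\one_{\Omega_j}\varphi_\ell(\ip\alpha t)\varphi_k(\ip\beta t)\big]\\
&=\sum_{s\leq\ell}\sum_{s'\leq k}D_{j,s,s'}(t)\leq D^*(t).
\end{align*}
There are at most $n^2$ choices for $(i,j)$. Thus $\Theta\leq9+6n^2D^*(t)$, as required.
\end{proof}

\subsection{Counting pairs}
Let $u,v$ be independent infinite random words. For $\ell\geq1$ we define
\[
c_\ell(t)=\E\big[\one_{\{u_1\neq v_1\}}\varphi_\ell(x_u-x_v)\big]\geq0.
\]
The event $u_1=v_1$ contributes exactly $\E\varphi_{\ell-1}(x_u-x_v)$ to $\E\varphi_\ell(x_u-x_v)$. Therefore
\begin{equation}\label{annulus}
c_\ell(t)=\E\,\psi_\ell(x_u-x_v)=\int\widehat{\psi_\ell}(\xi)\,|\widehat{\mu_t}(\xi)|^2\,d\xi.
\end{equation}
By \eqref{compare}, and the usual comparison with a Fej\'er kernel,
\begin{equation}\label{first}
\E N_n\geq m^n\,\P(|x_u-x_v|\leq m^{-n})\gg\int_{|\xi|\leq m^n}|\widehat{\mu_t}(\xi)|^2\,d\xi\gg\sum_{\ell=1}^nc_\ell(t).
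\end{equation}
We will show that $c_\ell$ converges very quickly, and that it is rarely small.

\begin{lemma}\label{converge}
We have $\big\|\sup_{k\geq\ell}|c_k-c_\ell|\big\|_{L^2(Q)}\ll m^{-9\ell/20}$.
\end{lemma}
\begin{proof}
For $k\geq2$,
\[
c_k(t)-c_{k-1}(t)=\E\big[\one_{\{u_1\neq v_1\}}\psi_k(\ip\alpha t)\big],\qquad\alpha=\Gamma(u)-\Gamma(v).
\]
We argue as for \eqref{plancherel}, with the two words $u,v$, with $L=0$ and with $H=\{u_1\}$. When $u_1\neq v_1$ we have $\alpha_{u_1}\geq0.9$. Let $\Psi_\xi$ be the function in Lemma \ref{freeze} for $V=\xi\alpha$. Plancherel's theorem in $t_{u_1}$, Lemma \ref{freeze} and \eqref{multiplier} give
\[
\|c_k-c_{k-1}\|_{L^2(Q)}^2\ll\int\widehat{\psi_k}(\xi)^2\,\E\int_{Q'}|\Psi_\xi|^2\,dt'\,d\xi\ll\int\frac{\widehat{\psi_k}(\xi)^2}{[\xi]^{19/10}}\,d\xi\ll m^{-9k/10}.
\]
Now take square roots and sum over $k>\ell$.
\end{proof}

For $y\in\R^m$ we let
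\[
F(y)=\int_1^2\log\big(m|P(\eta y)|^2\big)\,d\eta.
\]
The next lemma says that $F(y)$ can be very negative only when the coordinates of $y$ satisfy many approximate integer relations.

\begin{lemma}\label{mahler}
Let $r=\lfloor m/4\rfloor$. There is an absolute constant $C_0>0$ for which the following hold.
\begin{enumerate}
\item $F(y)\geq-C_0m$ for all $y\in\R^m$.
\item $\L(\{t\in Q:F(Tt)<-C_0\})\ll T^{-r}$ for all $T\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $P(0)=1$, Theorem \ref{turan} with $J=[0,2]$ shows that for all $y$ and all $x\geq0$,
\begin{equation}\label{tail}
\L(\{\eta\in[1,2]:|P(\eta y)|\leq e^{-x}\})\leq Ce^{-x/m},
\end{equation}
with $C$ absolute. Statement 1 follows.

Let $\Z_0^m=\{k\in\Z^m:\sum_ak_a=0\}$. We claim that there is $N=N(m)$ with the following property. If $F(y)<-C_0$, then there are $r$ linearly independent vectors $k\in\Z_0^m$ with $|k|\leq N$ and $|\ip ky|\leq N$. The claim implies statement 2. Indeed, there are finitely many such $r$-tuples, and each confines $t$ to a subset of $Q$ of measure $\ll T^{-r}$.

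Suppose that the claim fails, and choose a counterexample $y^{(N)}$ for each $N$. Pass to a subsequence along which, for each $k\in\Z_0^m$, either $\ip k{y^{(N)}}$ converges or its modulus tends to infinity. The $k$ of the first kind form a subgroup $\Lambda$ of rank less than $r$. Choose $y\in\R^m$ such that $\ip k{y^{(N)}}\to\ip ky$ for all $k\in\Lambda$. Let $\Lambda^\perp\subset\T^m$ be the annihilator of $\Lambda$.

Let $\eta\in[1,2]$ and $s\in\T$ be independent and uniform. Comparing Fourier coefficients, we see that $\eta y^{(N)}+(s,\ldots,s)$ converges in law on $\T^m$ to $\eta y+g$, where $g$ is an independent Haar distributed point of $\Lambda^\perp$. Adding $(s,\ldots,s)$ does not change $|P|$, and \eqref{tail} gives uniform integrability of $\log|P|$. Hence
\begin{equation}\label{limit}
\liminf_NF(y^{(N)})\geq\int_1^2\int_{\Lambda^\perp}\log\big(m|P(\eta y+g)|^2\big)\,dg\,d\eta.
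\end{equation}

To bound the inner integral, consider the functionals $\gamma_a(k)=k_a$ on the rational span of $\Lambda$. They span the dual space, and their sum is zero. Choose $\I_1\subset\I$ such that $(\gamma_a)_{a\in\I_1}$ is a basis. Then $-\sum_{a\in\I_1}\gamma_a=\sum_{a\notin\I_1}\gamma_a$. By Carath\'eodory's theorem for cones, this is a non-negative rational combination of at most $r$ of the $\gamma_a$. Clearing denominators gives $b\in\Z^m$, with non-negative entries and orthogonal to $\Lambda$, whose support $\I_2$ contains $\I_1$ and has at most $2r\leq m/2$ elements.

The circle $\{sb:s\in\T\}$ lies in $\Lambda^\perp$. For any $x\in\T^m$, the sum $\sum_ae(x_a+sb_a)$ is a polynomial in $e(s)$ with constant term $\sum_{a\notin\I_2}e(x_a)$. By Jensen's formula,
\[
\int_{\Lambda^\perp}\log\Big|\sum_{a\in\I}e(\eta y_a+g_a)\Big|\,dg\geq\int_{\Lambda^\perp}\log\Big|\sum_{a\notin\I_2}e(\eta y_a+g_a)\Big|\,dg.
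\]
No non-zero element of $\Lambda$ vanishes on $\I_2$, because $\I_1\subset\I_2$. Therefore $\Lambda^\perp$ projects onto the full torus $\T^{\I\setminus\I_2}$. By Lemma \ref{steinhaus}, the last integral is at least $\frac12\log(m/2)-C$. It follows that the right-hand side of \eqref{limit} is at least $-\log2-2C$. This is a contradiction once the absolute constant $C_0$ is large enough.
\end{proof}

\begin{prop}\label{lower}
For all $\epsilon\in(0,1)$ we have $\L(\{t\in Q:A(t)<\epsilon\})\ll\epsilon^{1000}$.
\end{prop}
\begin{proof}
The function $\widehat{\psi_\ell}$ is non-negative, and it is $\gg1$ on $[m^{\ell-1},2m^{\ell-1}]$. On this interval, the factors in \eqref{product} with $i\geq\ell$ have product $\gg1$. So \eqref{annulus} and Jensen's inequality give
\[
c_\ell(t)\gg m^{-1}\int_1^2\prod_{h=0}^{\ell-1}m|P(\eta m^ht)|^2\,d\eta\gg\exp\Big(\sum_{h=0}^{\ell-1}F(m^ht)\Big).
\]
Let $h_0=\lceil\ell/(2r)\rceil$. We apply statement 1 of Lemma \ref{mahler} to the terms with $h<h_0$, and statement 2 to the others. Outside a set of measure $\ll m^{-h_0r}\leq m^{-\ell/2}$, we obtain
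\[
\sum_{h=0}^{\ell-1}F(m^ht)\geq-C_0mh_0-C_0\ell\geq-4C_0\ell-C_0m.
\]
Put $\gamma=1/2000$. Because $C_0$ is absolute, we may assume that $e^{4C_0}\leq m^{\gamma/2}$. Then, for all sufficiently large $\ell$, we have $c_\ell(t)\geq2m^{-\gamma\ell}$ outside the set above.

By Lemma \ref{converge} and Chebyshev's inequality, $\sup_{k\geq\ell}|c_k-c_\ell|\leq m^{-\gamma\ell}$ outside a set of measure $\ll m^{-(9/10-2\gamma)\ell}\leq m^{-\ell/2}$. If $t$ avoids both sets, then $c_k(t)\geq m^{-\gamma\ell}$ for every $k\geq\ell$. For such $t$, \eqref{first} shows that $\E N_n/n\gg m^{-\gamma\ell}$ whenever $n\geq2\ell$. For $n<2\ell$ we have $\E N_n/n\geq1/(2\ell)\gg m^{-\gamma\ell}$.

Thus $A(t)\gg m^{-\gamma\ell}$ outside a set of measure $\ll m^{-\ell/2}=(m^{-\gamma\ell})^{1000}$. As this holds for all large $\ell$, the proposition follows.
\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem \ref{line}]
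By Propositions \ref{upper} and \ref{lower}, we have $A>0$ and $B<\infty$ almost everywhere on $Q$. At such parameters, Proposition \ref{criterion} and \eqref{nbhd} give
\[
\Phi^-\gg B^{-1/2},\qquad\Phi^+\ll B/A^3.
\]
The first inequality proves statement 2. Proposition \ref{lower} implies that $A^{-3}\in L^{201}(Q)$, since $603<1000$. By H\"older's inequality and Proposition \ref{upper},
\[
\int_Q\Phi^+\,dt\ll\|B\|_{L^{201/200}(Q)}\,\|A^{-3}\|_{L^{201}(Q)}<\infty.
\]
This proves statement 1.
\end{proof}

\section{Proof of Theorem \ref{favard}}\label{last}
Since $K_{cz}=cK_z$ for $c>0$, it suffices to consider $z\in\mathbb D^m$, where $\mathbb D$ is the closed unit disc. Let $t(z,\theta)=(\pi_\theta z_1,\ldots,\pi_\theta z_m)\in Q$. Then
\[
\pi_\theta(K_z(\delta))=X_{t(z,\theta)}(\delta).
\]
Consequently, for all $0<\delta<1/2$,
\begin{equation}\label{sandwich}
\frac1\pi\int_0^\pi\Phi^-(t(z,\theta))\,d\theta\leq\log(1/\delta)\Fav(K_z(\delta))\leq\frac1\pi\int_0^\pi\Phi^+(t(z,\theta))\,d\theta.
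\end{equation}
For each $\theta$, the image of Lebesgue measure on $\mathbb D^m$ under $z\mapsto t(z,\theta)$ has density at most $2^m$ on $Q$. By Fubini's theorem and statement 1 of Theorem \ref{line}, the right-hand side of \eqref{sandwich} is integrable in $z$. It is therefore finite for almost every $z$. In the same way, statement 2 shows that for almost every $z$ the integrand on the left is positive for almost every $\theta$. Neither side of \eqref{sandwich} depends on $\delta$, so the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{BK} S. Baker and H. Koivusalo, \emph{Quantitative recurrence and the shrinking target problem for overlapping iterated function systems}, arXiv preprint, 2023.

\bibitem{BaV} M. Bateman and A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. 17 (2010).

\bibitem{BLV} M. Bond, I. {\L}aba and A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. 136 (2014).

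\bibitem{BoV} M. Bond and A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012).

\bibitem{CSS} A. Chang, P. Shmerkin and V. Suomala, \emph{Sharp Favard length of random Cantor sets}, preprint, 2025.

\bibitem{Fal} K. J. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. 103 (1988).

\bibitem{FF} D.-J. Feng and Z. Feng, \emph{Typical self-affine sets with non-empty interior}, arXiv:2209.09126.

\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, \emph{Hausdorff dimension for randomly perturbed self affine attractors}, Comm. Math. Phys. 270 (2007).

\bibitem{LM} I. {\L}aba and C. Marshall, \emph{Vanishing sums of roots of unity and the Favard length of self-similar product sets}, Discrete Anal. (2022).

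\bibitem{LZ} I. {\L}aba and K. Zhai, \emph{The Favard length of product Cantor sets}, Bull. Lond. Math. Soc. 42 (2010).

\bibitem{Law} W. M. Lawton, \emph{A problem of Boyd concerning geometric means of polynomials}, J. Number Theory 16 (1983).

\bibitem{Mar} C. Marshall, \emph{Improved power laws for the Favard length problem in all dimensions}, preprint, 2025.

\bibitem{Mat} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990).

\bibitem{Naz} F. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994).

\bibitem{NPV} F. Nazarov, Y. Peres and A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, St. Petersburg Math. J. 22 (2011).

\bibitem{PSch} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).

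\bibitem{PSS} Y. Peres, K. Simon and B. Solomyak, \emph{Self-similar sets of zero Hausdorff measure and positive packing measure}, Israel J. Math. 117 (2000).

\bibitem{PS} Y. Peres and B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. 204 (2002).

\bibitem{Smy} C. J. Smyth, \emph{A Kronecker-type theorem for complex polynomials in several variables}, Canad. Math. Bull. 24 (1981).

\bibitem{Sol} B. Solomyak, \emph{Measure and dimension for some fractal families}, Math. Proc. Cambridge Philos. Soc. 124 (1998).

\bibitem{VV} D. Vardakis and A. Volberg, \emph{The Buffon's needle problem for random planar disk-like Cantor sets}, J. Math. Anal. Appl. 529 (2024).

\bibitem{Zha} S. Zhang, \emph{The exact power law for Buffon's needle landing near some random Cantor sets}, Rev. Mat. Iberoam. 36 (2020).

\end{thebibliography}
\end{document}
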